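# Singular Floquet spectrum for periodically driven Schrödinger equations in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We consider a confined quantum system subject to a time-periodic perturbation of arbitrary size. We prove that, for almost every frequency, the Floquet operator has no absolutely continuous spectrum, provided the transition rate per unit energy given by Fermi's golden rule is bounded on average. No condition is imposed on the gaps or on the multiplicities of the unperturbed levels. The result covers a large class of traps in $\mathbb R^3$, integrable or not, and bounded measurable potentials on flat three-dimensional tori. The main obstacle is that the resonant sites are not separated. We overcome it by means of a sum rule, obtained by making the frequency complex.*

## 1. Introduction and results

In this paper we prove the absence of absolutely continuous Floquet spectrum for a class of equations

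$$ i\psi_t=\big(H+V(\omega t)\big)\psi \tag{1.1}$$

in a Hilbert space $\mathcal H$. Here $\omega>0$, the self-adjoint operator $H$ has an orthonormal basis of eigenvectors $e_j$ with eigenvalues $1\le h_1\le h_2\le\dots\to\infty$, and

$$V(\theta)=\sum_{\ell\in\mathbb Z}V_\ell\, e^{-i\ell\theta},\qquad V_{-\ell}=V_\ell^*,$$

is a smooth family of bounded operators, not assumed small. The main example is a particle in a three-dimensional trap, stirred by a localised potential. We call $\mathcal U_\omega$ the Floquet operator, that is the propagator of (1.1) over one period.

The quasi-energies $h_j-\omega n$ of the unperturbed system are in general dense in $\mathbb R$, so the spectral type of $\mathcal U_\omega$ is a small divisor problem. Absolutely continuous spectrum means that probability can flow to infinite energy at a steady rate. The stability of confined systems, and in particular of the harmonic oscillator, has been studied since the work of Enss and Veselić [8]. Two methods have been used most.

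The first is due to Howland [13], and was extended by Nenciu [17] and Joye [14]. It excludes absolutely continuous spectrum for perturbations of any size, by conjugating them to trace class ones. It needs gaps in the spectrum of $H$ which grow with the energy.

The second is KAM theory, which gives pure point spectrum for small perturbations and most frequencies; see Combescure [4], Duclos and Šťovíček [6] and Wang [22]. In higher dimension it was developed by Eliasson and Kuksin [7] for the torus, by Grébert and Paturel [10] for the isotropic oscillator, and by Bambusi, Grébert, Maspero and Robert [1] for quadratic Hamiltonians. These results rely on the explicit structure of the levels and of the eigenfunctions. Very recently Shi and Wen [20] proved localisation at all couplings for the one-dimensional kicked rotor.

The nature of the spectrum when the gap conditions fail is recorded as an open problem, for instance, in [19]. For the traps considered below the mean number of levels per unit energy grows at least like the square of the energy. The classical motion may be chaotic, and nothing is known about the positions of individual levels. Our purpose is to obtain Howland's conclusion in this situation, at arbitrary coupling.

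Let us describe the strategy. We view (1.1) as a stationary problem on the lattice of time harmonics $n\in\mathbb Z$, and we cut the lattice in two. Then we give $\omega$ a positive imaginary part, using the cut as the origin of $n$. This produces amplification on one side of the cut and absorption on the other. We compare the determinant of this system with that of the system which absorbs on both sides.

The ratio of the two is the determinant of a reflection matrix. The logarithm of the first determinant is subharmonic in the frequency, and that of the second is harmonic in the quasi-energy. Hence the mean logarithm of the ratio can be estimated far from the real axis, where perturbation theory converges. The resulting sum rule says that the Green's function has few poles at complex frequencies. Absolutely continuous spectrum would force it to have many.

The use of subharmonicity goes back to Herman [11]. Sum rules with a Hilbert–Schmidt bound were used by Deift and Killip [5] and by Killip and Simon [15], there to prove the presence of absolutely continuous spectrum. A related identity for multilevel Landau–Zener transitions is the formula of Brundobler and Elser [3]. The principle that absolutely continuous spectrum requires asymptotically reflectionless propagation comes from the one-dimensional theory of Breimesser and Pearson [2] and Remling [18].

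Write $\langle t\rangle=(1+t^2)^{1/2}$. For a bounded operator $A$ with matrix elements $A_{jk}=(e_j,Ae_k)$, define

$$[A]^2=\sum_{j,k}\frac{|A_{jk}|^2}{h_jh_k}+\sup_{\lambda\ge1}\ \frac1\lambda\sum_{\min\{h_j,h_k\}\le\lambda}\frac{|A_{jk}|^2}{\langle h_j-h_k\rangle^{3/2}} . \tag{1.2}$$

The second term measures the golden rule rate, per unit energy, of the transitions with bounded energy transfer. The first is a mild condition on the other transitions.

**Theorem 1.** *Assume that for every $r>0$*

$$\sup_{\ell\in\mathbb Z}\ \langle\ell\rangle^{r}\big(\|V_\ell\|+[V_\ell]\big)<\infty. \tag{1.3}$$

*Then for almost every $\omega>0$ the operator $\mathcal U_\omega$ has no absolutely continuous spectrum.*

**Remarks.** (1) The exceptional frequencies cannot be removed. Take $h_j=j$ and $V(\theta)=e^{-i\theta}S+e^{i\theta}S^*$, with $Se_j=e_{j+1}$. Then (1.3) holds, and $\mathcal U_1=e^{-2\pi i(S+S^*)}$ is absolutely continuous.

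(2) Theorem 1 does not exclude singular continuous spectrum. We have not been able to decide whether (1.3) implies pure point spectrum for almost every $\omega$.

**Theorem 2.** *Let $H=-\Delta+U$ on $L^2(\mathbb R^3)$, where $U\in C^1(\mathbb R^3)$ satisfies*

$$U\ge1,\qquad |\nabla U|\le CU^{1/2},\qquad U(x)\to\infty\ \text{ as } |x|\to\infty .$$

*Let $V(\theta,x)$ be a real potential with $\langle x\rangle^\beta V\in C^\infty(\mathbb T;L^\infty(\mathbb R^3))$ for some $\beta>3$. Then for almost every $\omega$ the spectrum of $\mathcal U_\omega$ is purely singular.*

This includes all harmonic traps, with arbitrary frequencies $\alpha_i>0$. It also applies to an impurity in an alternating electric field, a model for which Graffi and Yajima [9] found absolutely continuous spectrum at resonance in one dimension.

**Corollary.** *Let $V_0$ be real, with all its derivatives $O(\langle x\rangle^{-\beta})$, $\beta>3$. For almost every $(\omega,f)\in(0,\infty)\times\mathbb R^3$, the Floquet operator of*

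$$-\Delta+\sum_{i=1}^3\alpha_i^2x_i^2+V_0(x)-(f\cdot x)\cos\omega t$$

*has purely singular spectrum.*

On tori no decay and no regularity in $x$ are needed.

**Theorem 3.** *Let $H=1-\Delta$ on any flat three-dimensional torus, or on a three-dimensional rectangular box with Dirichlet or Neumann conditions. Let $V\in C^\infty(\mathbb T;L^\infty)$ be any real potential. Then for almost every $\omega$ the spectrum of $\mathcal U_\omega$ is purely singular.*

Finally, for smoothing perturbations the geometry can be arbitrary.

**Theorem 4.** *Let $\Delta$ be the Laplacian of a closed $d$-dimensional manifold, or the Dirichlet Laplacian of any bounded open subset of $\mathbb R^d$. Let*

$$H=(1-\Delta)^{a/2},\qquad V(\theta)=\Phi\, v(\theta)\,\Phi,\qquad \Phi=(1-\Delta)^{-s},$$

*where $v$ is a smooth periodic family of bounded self-adjoint operators, $a>0$, $s\ge0$ and $d\le a+8s$. Then for almost every $\omega$ the spectrum of $\mathcal U_\omega$ is purely singular.*

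The endpoint $d=3$, $a=1$, $s=1/4$ is the positive frequency part of the Klein–Gordon equation with a time-periodic potential, on an arbitrary three-dimensional domain.

## 2. Technical set-up and propositions

### 2.1. The Floquet Hamiltonian

Scalar products are antilinear in the first entry, and $\|\cdot\|_q$ is the Schatten norm. On $\ell^2(\mathbb Z;\mathcal H)$ define

$$K_\omega=H-\omega n+\mathbf V,\qquad (\mathbf V\psi)_n=\sum_{n'}V_{n-n'}\psi_{n'} ,$$

where $n$ also denotes multiplication by the index. The operator $e^{-2\pi iK_\omega/\omega}$ is unitarily equivalent to $1\otimes\mathcal U_\omega$ [12], [23]. So it is enough to study $K_\omega$.

Fix an index $j_0$, set $\phi_p=\delta_{-p}\otimes e_{j_0}$, and let

$$F(E,\omega)=\lim_{\kappa\to0^+}\big(\phi_0,(K_\omega-E-i\kappa)^{-1}\phi_0\big).$$

The limit exists and is finite for almost every $E$, and it is a Borel function of $(E,\omega)$. The density of the absolutely continuous part of the spectral measure of $\phi_0$ is $\pi^{-1}\operatorname{Im}F$. Replacing $\phi_0$ with $\phi_p$ replaces $E$ with $E-\omega p$. By Fubini's theorem, Theorem 1 therefore follows if we show that, for every $j_0$,

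$$\operatorname{Im}F(E,\omega)=0\quad\text{for almost every }(E,\omega)\in\mathbb R\times(0,\infty). \tag{2.1}$$

### 2.2. The cut and complex frequencies

Set $m=n-\frac12$, and let $P_\pm$ be the projections on $\pm m>0$. Let $\Pi_R$ be the projection on the span of the vectors $\delta_n\otimes e_j$ with $|n|,j\le R$. Fix $0<\kappa\le1$. For $y\in\mathbb R$ and $\omega=\xi+i\sigma$ with $\sigma\ge0$, consider the following matrices on the range of $\Pi_R$:

$$A=\Pi_R(H+\mathbf V-y-\xi m)\Pi_R,\qquad \Gamma_-=\sigma|m|P_-,\qquad \Gamma_+=(\sigma|m|+\kappa)P_+ ,$$

$$T=A+i\Gamma_--i\Gamma_+,\qquad \tilde T=A-i\Gamma_--i\Gamma_+ . \tag{2.2}$$

Note that $T=\Pi_R(H+\mathbf V-y-\omega m-i\kappa P_+)\Pi_R$ is holomorphic in $\omega$, whereas $\tilde T$ is dissipative. They coincide when $\sigma=0$.

Let $W=P_-AP_++P_+AP_-$ be the coupling across the cut, and put $T_0=T-W$ and $\tilde T_0=\tilde T-W$. Define the functions of $(y,\omega)$

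$$D=\frac{\det T}{\det T_0},\qquad \tilde D=\frac{\det\tilde T}{\det\tilde T_0},\qquad L=\log\Big|\frac{\tilde D}{D}\Big| . \tag{2.3}$$

If $\sigma>0$ then $T_0$ is invertible, because each of its two blocks has a definite imaginary part. The blocks of $T_0$ and $\tilde T_0$ on the range of $P_-$ are adjoint to each other, and the other two blocks are equal. Hence

$$e^{L}=|\det\tilde T|/|\det T| . \tag{2.4}$$

For $\sigma=0$ we set $L=0$. For $p\ge1$ and $R\ge\max\{p,j_0\}$ define

$$F_p=(\phi_p,T^{-1}\phi_p),\qquad \tilde F_p=(\phi_p,\tilde T^{-1}\phi_p).$$

Finally, denote the Poisson mean in $y$ by

$$\mathbb E_\lambda g=\frac1\pi\int_{\mathbb R}\frac{\lambda\, g(y)}{y^2+\lambda^2}\,dy .$$

### 2.3. Main propositions

Theorem 1 follows from the two results below. All their constants are independent of $R$, $\kappa$, $\lambda$ and $p$.

**Proposition 1 (sum rule).** *One has $L\ge0$. For every compact interval $I$ there is a constant $C$ such that, for all large $\lambda$ and all $0\le\sigma\le1$,*

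$$\sup_{\xi\in I}\Big|\mathbb E_\lambda\log|\tilde D(\cdot,\xi+i\sigma)|\Big|\le C,\qquad \int_I\mathbb E_\lambda L(\cdot,\xi+i\sigma)\,d\xi\le C . \tag{2.5}$$

**Proposition 2.** *(i) For each $p\ge1$ and almost every $(E,\omega)\in\mathbb R\times(0,\infty)$,*

$$\lim_{\kappa\to0}\lim_{R\to\infty}F_p\big(E+\omega(p+\tfrac12),\omega\big)=F(E,\omega).$$

*(ii) Whenever $T$ is invertible,*

$$|F_p|\le1+e^{L}|1-i\tilde F_p|,\qquad |1-i\tilde F_p|\ge1 .$$

*Moreover $\int\log|1-i\tilde F_p|\,dy\le5$ on every interval of length at most $1$.*

*(iii) If $\lambda$ is large, $\lambda\le p<2\lambda$, $\sigma=\frac12\lambda^{-3/2}$ and $T$ is invertible, then $\operatorname{Im}F_p\le\lambda^{-1}e^{L}$.*

**Proof of Theorem 1.** Suppose that (2.1) fails. Then there are $c>0$, compact intervals $I\subset(0,\infty)$ and $J$ with $|J|<\min\{1,\min I\}$, and a set $\mathcal E\subset J\times I$ of positive measure on which

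$$\operatorname{Im}F\ge c,\qquad |F|\le1/c .$$

Let $Q$ be a compact neighbourhood of $J\times I$ in $\mathbb R\times(0,\infty)$. Let $\lambda$ be a large integer. By Proposition 2 (i) we can choose $\kappa$, and then $R$, so that

$$\int_Q\min\Big\{1,\big|F_p\big(E+\omega(p+\tfrac12),\omega\big)-F(E,\omega)\big|\Big\}\,dE\,d\omega\le\frac1\lambda\qquad(\lambda\le p<2\lambda). \tag{2.6}$$

*Step 1: counting the poles.* Set $\rho=\lambda^{-3/2}$. Let $\nu$ be the harmonic measure of the half-disc $\{|\zeta|<1,\ \operatorname{Im}\zeta>0\}$ at $\zeta_0=i/2$. For real $(y,\omega)$ we evaluate all functions at $(y,\omega+\rho\zeta)$, and we display only $\zeta$.

The polynomial $\det T_0(\zeta)$ has no zeros in the open half-disc, so $\log|\det T_0(\zeta_0)|=\int\log|\det T_0|\,d\nu$. Since $\det T(\zeta)$ is a polynomial too,

$$\mathcal G:=\int\log|D|\,d\nu-\log|D(\zeta_0)|\ge0 .$$

For any $w\in\mathbb C$ the function $(F_p-w)\det T$ is also a polynomial in $\zeta$. Hence, if $D(\zeta_0)\neq0$,

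$$\log|F_p(\zeta_0)-w|\le\mathcal G+\int\log|F_p-w|\,d\nu . \tag{2.7}$$

Because $L\ge0$, one has

$$\mathcal G\le\int\log|\tilde D|\,d\nu-\log|\tilde D(\zeta_0)|+L(\zeta_0).$$

Thus Proposition 1, applied on an interval slightly larger than $I$, gives

$$\int_I\mathbb E_\lambda Z_1\,d\omega\le C,\qquad Z_1:=\mathcal G+L(\zeta_0)+\int L\,d\nu\ \ge0 . \tag{2.8}$$

Fubini's theorem applies here: for fixed $R$, the function $\tilde D$ is a ratio of monic polynomials in $y$ whose roots stay in a bounded set.

*Step 2: choice of $p$.* From now on $y=E+\omega(p+\frac12)$, with $(E,\omega)\in J\times I$. For fixed $\omega$, the intervals covered by $y$ for $\lambda\le p<2\lambda$ are disjoint. They lie in $|y|\le C\lambda$, where the Poisson kernel is at least $1/(C\lambda)$. By (2.8), the average over $p$ of $\int_{J\times I}Z_1$ is therefore bounded uniformly in $\lambda$.

Using also Proposition 2 (ii), we find one value of $p$ for which

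$$Z:=Z_1+\int\log|1-i\tilde F_p|\,d\nu\ \ge 0$$

has integral at most $C$ over $J\times I$. So there is a constant $Z_0$, independent of $\lambda$, such that $Z\le Z_0$ on a subset $\mathcal E'\subset\mathcal E$ with $|\mathcal E'|\ge|\mathcal E|/2$.

*Step 3: the contradiction.* Let $(E,\omega)\in\mathcal E'$, and take $w=F(E,\omega)$. For large $\lambda$, Proposition 2 (iii) gives $\operatorname{Im}F_p(\zeta_0)\le\lambda^{-1}e^{Z_0}\le c/2$. Hence $|F_p(\zeta_0)-w|\ge c/2$. On the boundary of the half-disc, Proposition 2 (ii) gives

$$\log|F_p-w|\le\log\min\{1,|F_p-w|\}+\log(2+1/c)+L+\log|1-i\tilde F_p| .$$

We insert this in (2.7). The first term on the right is non-positive, so we may drop it on the arc. We obtain

$$\int_{-1}^1\log\min\{1,|F_p(t)-w|\}\,d\nu(t)\ge\log(c/2)-\log(2+1/c)-Z_0 .$$

By Jensen's inequality there is $c'>0$, independent of $\lambda$, such that

$$\int_{-1}^1\min\{1,|F_p(t)-F(E,\omega)|\}\,d\nu(t)\ge c'\qquad\text{on }\mathcal E'. \tag{2.9}$$

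On the other hand, for real $t$ the point $(y,\omega+\rho t)$ corresponds, in the variables of (2.6), to

$$\big(E-\rho t(p+\tfrac12),\ \omega+\rho t\big).$$

This is a translate of $(E,\omega)$ by a vector of size $O(\lambda^{-1/2})$. Translations of a measurable function are continuous for local convergence in measure. Together with (2.6), this shows that the integral over $J\times I$ of the left hand side of (2.9) tends to zero as $\lambda\to\infty$. This contradicts (2.9). ∎

## 3. Determinants and bounds

### 3.1. The reflection matrix

**Lemma 3.1.** *Let $A$ be a Hermitian matrix. Let $\Gamma_\pm=P_\pm\Gamma_\pm P_\pm\ge0$ satisfy $\Gamma:=\Gamma_-+\Gamma_+\ge\gamma>0$, and define $T,\tilde T$ by (2.2). Then $|\det T|\le|\det\tilde T|$. If $T$ is invertible, then*

$$\|T^{-1}\|\le3\gamma^{-1}|\det\tilde T|/|\det T| .$$

**Proof.** With $B=\Gamma^{-1/2}A\Gamma^{-1/2}$ one has $G:=\Gamma^{1/2}\tilde T^{-1}\Gamma^{1/2}=(B-i)^{-1}$. So $\|G\|\le1$, and $1+2iG$ is unitary. Its compression $r$ to the range of $P_-$, the reflection matrix, is a contraction.

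Since $T=\tilde T+2i\Gamma_-$, we have $\det T=\det\tilde T\,\det r$, and the first claim follows. All singular values of $r$ are at most $1$, so that $\|r^{-1}\|\le|\det r|^{-1}$. The identity

$$\Gamma^{1/2}T^{-1}\Gamma^{1/2}=G-2i\,GP_-r^{-1}P_-G$$

then gives the second claim. ∎

### 3.2. Bounds far from the real axis

Fix $M=2+8\sum_\ell\|V_\ell\|$. On the range of $\Pi_R$ consider $\mathcal D=\bigoplus_n(H-z_n)$, where $|\operatorname{Im}z_n|\ge M/2$. Write $\Pi_R\mathbf V\Pi_R=\mathbf V_0+W$. Write also $\mathcal D^{-1}=N\Theta N$, with $N=|\mathcal D|^{-1/2}$ and $\Theta$ diagonal and unitary. Set

$$X=\Theta NWN,\qquad Y=\Theta N\mathbf V_0N,\qquad d=\frac{\det(\mathcal D+\mathbf V_0+W)}{\det(\mathcal D+\mathbf V_0)} .$$

**Lemma 3.2.** *One has*

$$\big|\log|d|\big|\le2\|X\|_2^2, \tag{3.1}$$

$$\Big|\log|d|+\tfrac12\operatorname{Re}\operatorname{tr}X^2\Big|\le C\big(\|X\|_3^3+\|YX\|_{3/2}\|X\|_3\big). \tag{3.2}$$

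**Proof.** We have $\|X\|,\|Y\|\le1/4$ and $d=\det(1+X')$, with $X'=(1+Y)^{-1}X$. The matrix $X'$ exchanges the ranges of $P_-$ and $P_+$, so $\operatorname{tr}X'=0$. Its eigenvalues $\mu$ satisfy $|\mu|\le1/3$, hence

$$|\log(1+\mu)-\mu|\le|\mu|^2,\qquad |\log(1+\mu)-\mu+\mu^2/2|\le|\mu|^3 .$$

We sum over the eigenvalues and use Weyl's inequality $\sum|\mu|^q\le\|X'\|_q^q$ [21]. This gives (3.1), and it gives (3.2) with $X'$ in place of $X$ on the left. Finally $X'-X=-(1+Y)^{-1}YX$, so Hölder's inequality yields

$$|\operatorname{tr}X'^2-\operatorname{tr}X^2|\le C\|YX\|_{3/2}\|X\|_3 . \qquad ∎$$

**Remark.** A block $X_{nn'}$ vanishes unless $n$ and $n'$ are on opposite sides of the cut. For each $\ell$ there are at most $|\ell|$ such pairs with $n-n'=\ell$, and they satisfy $|m|+|m'|=|\ell|$.

**Lemma 3.3.** *For every $b>0$ there is a constant $C$ such that $\big|\mathbb E_\lambda\log|\tilde D(\cdot,\xi+i\sigma)|\big|\le C$ for all $|\xi|\le b$, $\sigma\ge0$ and $\lambda\ge M$.*

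**Proof.** As polynomials in $y$, both $\det\tilde T$ and $\det\tilde T_0$ have all their roots in the closed lower half-plane. Hence the Poisson mean equals $\log|\tilde D|$ evaluated at $y=i\lambda$. This value is of the form $\log|d|$, with $\operatorname{Re}z_n=\xi m$ and $\operatorname{Im}z_n\ge\lambda$. For $h\ge1$,

$$\frac{h}{|h-z_n|}\le1+\frac{|z_n|}{\operatorname{Im}z_n}\le2+b|m| .$$

By the first term of (1.2) and the Remark, $\|X\|_2^2\le C\sum_\ell\langle\ell\rangle^3[V_\ell]^2$. We conclude by (3.1). ∎

The next estimate is the only place where the golden rule term of (1.2) is used.

**Lemma 3.4.** *There is a constant $C$ such that $\big|\mathbb E_\lambda\log|D(\cdot,i\sigma)|\big|\le C$ for all $M\le\sigma\le M+1$ and $\lambda\ge1$.*

**Proof.** Here $D$ is of the form $d$, with $z_n=y\pm i\gamma_n$ for $\pm m>0$, and $M/2\le\gamma_n\le C|m|$. In particular $|h-z_n|\ge\langle h-y\rangle$.

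Write $h_{jk}=\min\{h_j,h_k\}$. Splitting the sum dyadically in $h_{jk}/\lambda$, we get from (1.2)

$$\sum_{j,k}\frac{|(V_\ell)_{jk}|^2}{\lambda\,\langle h_{jk}/\lambda\rangle^{3/2}\langle h_j-h_k\rangle^{3/2}}\le C[V_\ell]^2 . \tag{3.3}$$

We estimate the two contributions to (3.2) separately.

1\. *The remainder.* Put $G_y=\langle H-y\rangle^{-1}$ and $a_\ell(y)=\|G_y^{1/2}V_\ell G_y^{1/2}\|_3$. The blocks $X_{nn'}$ and $Y_{nn'}$ have Schatten 3-norm at most $a_{n-n'}$. By the Remark,

$$\|X\|_3\le\sum_\ell|\ell|a_\ell,\qquad \|YX\|_{3/2}\le\Big(\sum_\ell a_\ell\Big)\Big(\sum_\ell|\ell|a_\ell\Big).$$

So the right hand side of (3.2) is at most $C(\sum_\ell\langle\ell\rangle a_\ell)^3$.

Complex interpolation between the operator norm and the Hilbert–Schmidt norm [21], applied to $z\mapsto G_y^{3z/4}V_\ell G_y^{3z/4}$ at $z=2/3$, gives

$$a_\ell^3\le\|V_\ell\|\sum_{j,k}\frac{|(V_\ell)_{jk}|^2}{\langle h_j-y\rangle^{3/2}\langle h_k-y\rangle^{3/2}} .$$

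Now we use the elementary bounds

$$\langle u\rangle^{-3/2}\langle u'\rangle^{-3/2}\le C\langle u-u'\rangle^{-3/2}\big(\langle u\rangle^{-3/2}+\langle u'\rangle^{-3/2}\big),\qquad \mathbb E_\lambda\langle h-y\rangle^{-3/2}\le \frac{C}{\lambda\langle h/\lambda\rangle^{3/2}} .$$

With (3.3) they imply $\mathbb E_\lambda a_\ell^3\le C\|V_\ell\|[V_\ell]^2$. By Minkowski's inequality and (1.3), the mean of the remainder is bounded.

2\. *The quadratic term.* One has

$$\operatorname{tr}X^2=2\sum_{n\le0<n'}\ \sum_{j,k}\frac{|(V_{n-n'})_{jk}|^2}{(h_j-y+i\gamma_n)(h_k-y-i\gamma_{n'})},$$

with all indices restricted by $R$. Set

$$\alpha=h_j+i(\lambda+\gamma_n),\qquad \alpha'=h_k-i(\lambda+\gamma_{n'}),\qquad \delta=h_j-h_k+i(\gamma_n+\gamma_{n'}).$$

By partial fractions,

$$\mathbb E_\lambda\frac1{(h_j-y+i\gamma_n)(h_k-y-i\gamma_{n'})}=\frac1\delta\Big(\frac1{\alpha'}-\frac1\alpha\Big)=\frac1{\alpha\alpha'}+\frac{2i\lambda}{\delta\alpha\alpha'} . \tag{3.4}$$

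Since $|\alpha'-\bar\alpha|\le|\delta|$, we have $|\operatorname{Im}(\alpha\alpha')|\le|\alpha||\delta|$. Therefore

$$|\operatorname{Im}(\delta\alpha\alpha')|\le(\gamma_n+\gamma_{n'})|\alpha\alpha'|+|\alpha||\delta|^2 .$$

Using $\operatorname{Re}(i/u)=\operatorname{Im}u/|u|^2$ and $|\alpha'|\ge\lambda$, we find that the real part of (3.4) has modulus at most

$$\frac3{|\alpha\alpha'|}+\frac{2\lambda(\gamma_n+\gamma_{n'})}{|\delta|^2|\alpha\alpha'|}\le\frac3{h_jh_k}+\frac{C|n-n'|}{\lambda\langle h_{jk}/\lambda\rangle^2\langle h_j-h_k\rangle^2} .$$

By (1.2), (3.3) and the Remark, $|\mathbb E_\lambda\operatorname{Re}\operatorname{tr}X^2|\le C\sum_\ell\langle\ell\rangle^2[V_\ell]^2$. ∎

## 4. Proof of Proposition 1

Lemma 3.1 and (2.4) give $L\ge0$. The first bound in (2.5) is Lemma 3.3. In the second we may assume $\sigma>0$.

Choose $b$ with $I\subset(-b,b)$, and consider the rectangle

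$$\{\,|\operatorname{Re}\omega|<b,\quad \sigma<\operatorname{Im}\omega<\sigma+2M\,\}.$$

Let $\nu_\sigma$ be its harmonic measure at the centre $i(\sigma+M)$. On the segment $I+i\sigma$, the density of $\nu_\sigma$ is bounded below by a positive constant independent of $\sigma$.

For each real $y$ the function $D(y,\cdot)$ is holomorphic in the upper half-plane. So $\log|D|=\log|\tilde D|-L$ is subharmonic there, and

$$\int L(y,\omega)\,d\nu_\sigma(\omega)\le\int\log|\tilde D(y,\omega)|\,d\nu_\sigma(\omega)-\log|D(y,i(\sigma+M))| .$$

Apply $\mathbb E_\lambda$. The two terms on the right are bounded by Lemmas 3.3 and 3.4. Since $L\ge0$, we may keep on the left only the segment $I+i\sigma$. ∎

## 5. Proof of Proposition 2

### 5.1. Proof of Proposition 2 (i): removing the cut-offs

Fix $\omega>0$ and write $K=K_\omega$. Set $E'=y-\omega/2=E+\omega p$, so that $T=\Pi_R(K-E'-i\kappa P_+)\Pi_R$.

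On the range of $P_-$ the operator $H-\omega n$ has compact resolvent, and hence so does $K_-=P_-KP_-$. Discarding a null set, we assume that $E'$ is not an eigenvalue of $K$ or of $K_-$, and that $F(E,\omega)$ exists and is finite.

If $(K-E'\pm i\kappa P_+)\psi=g$, then taking the imaginary part and projecting with $P_-$ we obtain

$$\kappa\|P_+\psi\|^2\le|(\psi,g)|,\qquad \|P_-\psi\|\le C(\|g\|+\|P_+\psi\|), \tag{5.1}$$

where $C$ depends on $(E',\omega)$ but not on $\kappa$. So both operators $K-E'\pm i\kappa P_+$ are bounded below. As they are adjoint to each other, they are invertible.

The bounds (5.1) also hold for the truncated operators, uniformly for large $R$. Indeed, otherwise there would be normalised eigenvectors of $\Pi_RK_-\Pi_R$ with eigenvalues tending to $E'$. They would be bounded in the graph norm of $H-\omega n$, and a limit point would be an eigenvector of $K_-$ with eigenvalue $E'$.

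Thus $\|T^{-1}\|$ is bounded as $R\to\infty$. Since $\Pi_R\mathbf V(1-\Pi_R)\to0$ strongly, we deduce that

$$\lim_{R\to\infty}F_p=F^\kappa:=\big(\phi_p,(K-E'-i\kappa P_+)^{-1}\phi_p\big).$$

Now put

$$\psi=(K-E'-i\kappa)^{-1}\phi_p,\qquad \chi=(K-E'+i\kappa P_+)^{-1}\phi_p .$$

Then $(\phi_p,\psi)\to F(E,\omega)$ as $\kappa\to0$. The resolvent identity and (5.1) give

$$|F^\kappa-(\phi_p,\psi)|=\kappa\,|(\chi,P_-\psi)|\le C(1+|F^\kappa|)^{1/2}\,\|\kappa^{1/2}P_-\psi\| . \tag{5.2}$$

The vectors $\kappa^{1/2}\psi$ are bounded, because $\kappa\|\psi\|^2=\operatorname{Im}(\phi_p,\psi)$. They satisfy $(K-E')\kappa^{1/2}\psi\to0$. Since $E'$ is not an eigenvalue of $K$, they converge weakly to zero.

Their projections $\kappa^{1/2}P_-\psi$ are bounded in the graph norm of $H-\omega n$. By compactness they converge to zero in norm. Then (5.2) implies $F^\kappa\to F(E,\omega)$. ∎

### 5.2. Proof of Proposition 2 (ii)

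Let $\sigma>0$. Apply Lemma 3.1 with $\Gamma_-$ replaced by $\Gamma_-+\phi_p(\phi_p,\cdot)$. This gives

$$|\det T|\,|1+iF_p|\le|\det\tilde T|\,|1-i\tilde F_p| ,$$

and the bound on $|F_p|$ follows from (2.4). For $\sigma=0$ the bound is obvious, since $F_p=\tilde F_p$.

For $\operatorname{Im}y\ge0$ the rational function $\tilde F_p$ of $y$ satisfies $\operatorname{Im}\tilde F_p\ge0$ and $|\tilde F_p|\le1/\operatorname{Im}y$. Hence $\log|1-i\tilde F_p|$ is non-negative and harmonic in the upper half-plane, and it is at most $\log2$ on the line $\operatorname{Im}y=1$. By the Poisson formula, its integral over a real interval of length at most $1$ does not exceed $2\pi\log2<5$. ∎

### 5.3. Proof of Proposition 2 (iii): the source does not see the cut

Let $F_p^0=(\phi_p,T_0^{-1}\phi_p)$. The vector $\phi_p$ lies in the range of $P_-$, where $T_0$ has positive imaginary part. So $\operatorname{Im}F_p^0\le0$.

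We use the resolvent identity twice. The term of first order in $W$ vanishes, and we obtain

$$|F_p-F_p^0|\le\|W(T_0^*)^{-1}\phi_p\|\,\|T^{-1}\|\,\|WT_0^{-1}\phi_p\| .$$

By Lemma 3.1, $\|T^{-1}\|\le12\lambda^{3/2}e^{L}$. It is therefore enough to show that the other two factors are $O(\lambda^{-r})$ for every $r$, uniformly in all the other parameters.

On the range of $P_-$ write

$$T_0=\Gamma_-^{1/2}(B+i)\Gamma_-^{1/2},\qquad B=B^* .$$

Introduce the weight

$$\chi(n)=\min\big\{(|m|-p/4)_+,\ p/4\big\},$$

and let $\operatorname{ad}$ denote the commutator with $\chi$.

If $\chi(n)\ne\chi(n')$, one of $|m|$, $|m'|$ exceeds $p/4$. With $\ell=n-n'$, this implies $|mm'|^{1/2}\ge p/(C|\ell|)$. So for $r\ge1$ the $(n,n')$ block of $\operatorname{ad}^rB$ has norm at most

$$\frac{|\ell|^r\|V_\ell\|}{\sigma|mm'|^{1/2}}\le\frac{C|\ell|^{r+1}\|V_\ell\|}{\sigma p} .$$

Hence $\|\operatorname{ad}^rB\|\le C_r\lambda^{1/2}$. Since $\|(B\pm i)^{-1}\|\le1$, Leibniz' rule gives

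$$\|\operatorname{ad}^r(B\pm i)^{-1}\|\le C_r\lambda^{r/2}.$$

The weight equals $p/4$ at the site of $\phi_p$, and it vanishes for $|m|\le p/4$. Therefore

$$\big\|1_{|m|\le p/4}\,(B\pm i)^{-1}\phi_p\big\|\le C_r\,p^{-r}\lambda^{r/2}\le C_r\lambda^{-r/2}.$$

The factors $\Gamma_-^{-1/2}$ cost only a fixed power of $\lambda$, and $\|T_0^{-1}\|\le4\lambda^{3/2}$. Finally, by the Remark in Section 3.2,

$$\|W1_{|m|>p/4}\|\le\sum_{|\ell|>p/4}\|V_\ell\|=O(\lambda^{-r})$$

for every $r$. The assertion follows. ∎

## 6. Proof of Theorems 2, 3 and 4

In each case we verify (1.3). We shall use the inequality $2/(h_jh_k)\le h_j^{-2}+h_k^{-2}$. It shows that the first term of (1.2) is at most

$$\tfrac12\big(\|H^{-1}A\|_2^2+\|AH^{-1}\|_2^2\big). \tag{6.1}$$

### 6.1. Traps: proof of Theorem 2

Since $U\to\infty$, the operator $H$ has compact resolvent. For $q\in\mathbb N$ let $Q_q$ be its spectral projection on $[q,q+1)$. The following lemma is proved in Appendix A1.

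**Lemma 6.1.** *One has $\|\langle x\rangle^{-3/2}Q_q\|^2\le Cq^{-1/2}$. Moreover, for $g\in L^2\cap L^\infty$ and $\lambda\ge1$,*

$$\sum_{q\le\lambda}\|gQ_q\|_2^2\le C\lambda^{3/2}\|g\|_{L^2}^2 . \tag{6.2}$$

Let $A$ be multiplication by a function with $|A(x)|\le\langle x\rangle^{-\beta}$. Set $g=\langle x\rangle^{3/2-\beta}$, which is in $L^2$ because $\beta>3$. For $q\le q'$ we have

$$\|Q_qAQ_{q'}\|_2^2\le\|gQ_q\|_2^2\,\|\langle x\rangle^{-3/2}Q_{q'}\|^2\le Cq^{-1/2}\|gQ_q\|_2^2 ,$$

and the same holds for $A^*$. Summing over $q'$ with the weight $\langle q-q'\rangle^{-3/2}$, we bound the sum in the second term of (1.2) by

$$C\sum_{q\le\lambda}q^{-1/2}\|gQ_q\|_2^2\le C\lambda .$$

The last step uses (6.2) on dyadic intervals. In the same way, (6.1) is at most $C\sum_qq^{-2}\|gQ_q\|_2^2<\infty$.

We have shown that $\|A\|+[A]\le C\|\langle x\rangle^\beta A\|_{L^\infty}$. This implies (1.3). ∎

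**Proof of the Corollary.** Assume $\omega\neq2\alpha_i$ for all $i$, and set

$$a_i=\frac{2f_i}{4\alpha_i^2-\omega^2},\qquad \mathsf q(t)=a\cos\omega t .$$

With a suitable real phase $\vartheta(t)$, the substitution

$$\psi(t,x)=e^{i\vartheta(t)+i\dot{\mathsf q}(t)\cdot x/2}\,u(t,x-\mathsf q(t))$$

leads to the Hamiltonian

$$-\Delta+1+\sum_i\alpha_i^2x_i^2+V_0(x+a\cos\omega t).$$

The two Floquet operators are unitarily equivalent up to a constant phase. For each fixed $a$, Theorem 2 applies to the new Hamiltonian. The corresponding functions $F$ are jointly Borel in $(E,\omega,a)$. By Fubini's theorem the spectrum is singular for almost every $(\omega,a)$, that is for almost every $(\omega,f)$. ∎

### 6.2. Tori and boxes: proof of Theorem 3

Extend $V$ evenly across the faces of the box. The problem on the box is then the restriction of a problem on a torus to an invariant subspace, so it is enough to consider tori.

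Subtracting from $V(\theta,\cdot)$ its spatial mean only multiplies $\mathcal U_\omega$ by a phase. Hence we need to estimate $[A]$ only for functions $A$ with zero mean.

The eigenvectors are labelled by the dual lattice $\Lambda^*$, with $h_k=1+|k|^2$ and $A_{k+\eta,k}=\hat A(\eta)$. Fix a basis of $\Lambda^*$. For each non-zero $\eta\in\Lambda^*$, some basis vector $e$ satisfies $|e\cdot\eta|\ge c$, with $c>0$ depending only on the basis.

Along any lattice line $k+\mathbb Ze$, the differences $h_{k+\eta}-h_k$ form an arithmetic progression with step at least $2c$ in modulus. In dimension three only $O(\lambda)$ such lines meet the ball $|k|^2\le\lambda$. Therefore

$$\sum_{h_k\le\lambda}\langle h_{k+\eta}-h_k\rangle^{-3/2}\le C\lambda$$

uniformly in $\eta\ne0$. So the second term of (1.2) is at most $C\sum_\eta|\hat A(\eta)|^2$. The same bound holds for (6.1), because $\sum_kh_k^{-2}<\infty$. Thus $[A]\le C\|A\|_{L^2}$, and (1.3) follows. ∎

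### 6.3. Arbitrary domains: proof of Theorem 4

Let $\mu_j^2$ be the eigenvalues of $1-\Delta$, so that $h_j=\mu_j^a$ and $\Phi$ has eigenvalues $\Phi_j=\mu_j^{-2s}$. Weyl's upper bound $\#\{j:\mu_j\le\mu\}\le C\mu^d$ and the condition $8s\ge d-a$ give

$$\sum_{h_j\le\lambda}\Phi_j^4\le C\lambda .$$

Let $A=\Phi v\Phi$ with $v$ bounded. Since $\Phi_k\le\Phi_j$ when $h_k\ge h_j$, we have

$$\sum_{k:\,h_k\ge h_j}\big(|A_{jk}|^2+|A_{kj}|^2\big)\le2\|v\|^2\Phi_j^4 .$$

Hence the second term of (1.2) is at most $C\|v\|^2$. The first is at most $2\|v\|^2\sum_j\Phi_j^4h_j^{-2}\le C\|v\|^2$. Again (1.3) follows. ∎

## Appendix A1. Proof of Lemma 6.1

We use a multiplier of Morawetz type [16]. Let $a(x)=\langle x\rangle$ and

$$\mathcal Mu=2\nabla a\cdot\nabla u+(\Delta a)u .$$

For $u\in C_c^\infty(\mathbb R^3)$, integration by parts gives

$$\operatorname{Re}\big((H-q)u,\mathcal Mu\big)=\int\Big(2\,\nabla\bar u\cdot a''\nabla u-\tfrac12(\Delta^2a)|u|^2-(\nabla a\cdot\nabla U)|u|^2\Big)dx .$$

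The Hessian satisfies $a''\ge\langle x\rangle^{-3}$, and all derivatives of $a$ are bounded. Moreover

$$\int|\nabla U||u|^2\le C\|u\|\,\|U^{1/2}u\|\le C\|u\|\,\|H^{1/2}u\| .$$

Hence

$$\|\langle x\rangle^{-3/2}\nabla u\|^2\le C\big(\|u\|+\|(H-q)u\|\big)\|H^{1/2}u\| . \tag{A1.1}$$

Next we take the scalar product of $(H-q)u$ with $\langle x\rangle^{-3}u$. Since $\nabla(U^{1/2})$ is bounded, $U\le C\langle x\rangle^2$, and we obtain

$$q\,\|\langle x\rangle^{-3/2}u\|^2\le\|\langle x\rangle^{-3/2}\nabla u\|^2+C\|u\|^2+\|u\|\,\|(H-q)u\| . \tag{A1.2}$$

As $C_c^\infty$ is a core for $H$, both inequalities extend to its domain. If $u$ is in the range of $Q_q$, then $\|(H-q)u\|\le\|u\|$ and $\|H^{1/2}u\|\le(q+1)^{1/2}\|u\|$. So (A1.1) and (A1.2) give the first assertion.

For the second, the kernel of $e^{-tH}$ is non-negative and is dominated by the free heat kernel, because $U\ge0$. Therefore

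$$\sum_{q\le\lambda}\|gQ_q\|_2^2\le e^4\,\|g\,e^{-H/\lambda}\|_2^2\le C\lambda^{3/2}\|g\|_{L^2}^2 . \qquad ∎$$
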